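\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}\ }
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Logarithmic excess and log-correlated Gaussian fluctuations of shortest path lengths along the edges of Poisson line tessellations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the length $D(o,x)$ of the shortest path between two distant locations along the edges of a stationary and isotropic Poisson line tessellation. To first order this is the Euclidean distance $|x|$. For the mean of the excess $D(o,x)-|x|$, logarithmic upper and lower bounds were known which differ by a factor of almost five. We show that there are constants $\mu,\sigma>0$ such that the excess has mean $\mu\log|x|+O(1)$ and standard deviation $\sigma\sqrt{\log|x|}+O(1)$, and that it is asymptotically normal. The path lengths to points on a large circle are asymptotically jointly Gaussian with logarithmic correlations. For unit length intensity we prove $1/2\le\mu\le\pi^2/8$, so the routes of Aldous and Kendall are not asymptotically optimal. As an application we obtain a second-order limit theorem for the typical shortest path length in telecommunication networks with two hierarchy levels.

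\medskip\noindent{\it AMS subject classification}: 60D05, 60F05, 60G55, 60K35, 90B15
\end{abstract}

\section{Introduction}

Poisson line tessellations (PLT) are a standard model for road systems and for the cable networks laid along them. A connection has to follow the edges of the tessellation, and its cost is governed by the length of the shortest path. Voss, Gloaguen and Schmidt \cite{VGS} showed for a large class of stationary tessellations that this length is asymptotically a constant $\xi\ge1$ times the Euclidean distance. From this they derived a Weibull limit for the typical shortest path length in networks with two hierarchy levels. For the PLT they found $\xi=1$. At this order the network cannot be told apart from free space, and its whole effect lies in the \emph{excess} of the shortest path over the straight connection.

The excess over a distance $n$ was studied by Aldous and Kendall \cite{AK}. They delete all lines which separate source and destination and follow the boundary of the cell that remains. If the lines have unit length per unit area, this route has mean excess $(2\pi/3)\log n+O(1)$. Kendall \cite{K11} analysed the fluctuations of such routes and asked how they compare with true shortest paths. For the latter he proved that the mean excess is asymptotically at least $\pi(\log4-5/4)\log n$. The two constants are about $2.09$ and $0.43$. To our knowledge it has remained open whether the mean excess of true shortest paths has an asymptotic constant at all, and neither the order of its fluctuations nor a limit law has been found. Exact distributions are available for lines with two directions \cite{CDD} and for paths with at most one turn \cite{GJH}.

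Here we settle these questions. The excess has mean $\mu\log n+O(1)$, standard deviation $\sigma\sqrt{\log n}+O(1)$ with $\sigma>0$, and a Gaussian limit. Viewed as a function of the destination on a circle of radius $n$, it is a log-correlated field with Gaussian limits. This may be compared with rotation invariant first-passage models of short range, where recent work gives variance bounds of the form $n^{1-\varepsilon}$ \cite{AB,BSS}. We do not obtain $\mu$ and $\sigma$ in closed form. We do prove $1/2\le\mu\le\pi^2/8\approx1.23$, which improves both earlier bounds. The upper bound comes from an explicit route built from precisely those lines which are deleted in \cite{AK}.

The main tool is a deterministic maximum principle for the direction of a shortest path in a line arrangement. It implies that, at distance $r$ from an endpoint, only a few lines of slope $O(r^{-1/2})$ can be used. The problem then reduces to a scale invariant variational problem for the improper line process of \cite{K11,K14}, which is almost additive over dyadic scales. Related rules for discarding lines occur in computational geometry, see e.g. \cite{EH,KV,Lik}. Our dyadic treatment of the variance is of the kind used for the range of random walks \cite{LG}.

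Section~\ref{s:model} describes the model, and Section~\ref{s:res} contains the main results, Theorems~\ref{t:clt} and~\ref{t:field}. They are proved in Section~\ref{s:proof}, with the geometric part deferred to the Appendix. Section~\ref{s:app} treats the explicit route, the typical shortest path length and anisotropic line processes. Open problems are collected in Section~\ref{s:con}.

\section{Stochastic modelling of road networks}\label{s:model}

We first fix the notation. Background on line processes and Palm distributions can be found in \cite{LP,SW}.

\subsection{Poisson line tessellations and shortest paths}

A line in $\R^2$ is described by its direction $\theta\in[0,\pi)$ and its signed distance $p$ from the origin $o$. Put $\Theta=dp\,d\theta$. The PLT $T_\gamma$ is generated by a Poisson process of lines with intensity measure $(\gamma/\pi)\Theta$. Its edge set $T_\gamma^{(1)}$ is the union of these lines and has mean length $\gamma$ per unit area. Note that $T_\gamma$ has the distribution of $T_1/\gamma$.

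For two points $u,u'$ of the edge set, $c(u,u')$ is the length of a shortest path between them within the edge set. Such a path is called a \emph{geodesic}. For $x\in\R^2$ let $\hat x$ be the nearest point of the edge set, and put
\[
D(x,x')=|x-\hat x|+c(\hat x,\hat x')+|\hat x'-x'|\,.
\]
The point $\hat x$ belongs to the closed cell containing $x$. Hence no line strictly separates $x$ from $\hat x$.

\subsection{The typical shortest path length}\label{s:typ}

In the network model of \cite{VGS}, high-level and low-level components form conditionally independent Poisson processes on $T^{(1)}_\gamma$. The high-level components have linear intensity $\lambda_\ell$, and $\kappa=\gamma/\lambda_\ell$ is the scaling factor. Seen from a typical low-level component at $o$, the edge set is $T_\gamma^{(1)}\cup L_o$, where $L_o$ is an independent line through $o$ with uniform direction. The high-level components are again a Poisson process on this set. Let $R^*$ be the Euclidean distance from $o$ to the nearest of them, and let $C^*$ be the length of the shortest path to that component.

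\section{Limit theorems for shortest path lengths}\label{s:res}

We write $\sd$ for the standard deviation. The two theorems are stated for $\gamma=1$. For general $\gamma$, the constants $\mu$ and $\sigma$ have to be divided by $\gamma$.

\subsection{Asymptotic normal distribution of the excess}

\begin{thm}\label{t:clt}
There are constants $\mu\in[1/2,\pi^2/8]$ and $\sigma\in(0,\infty)$ such that, as $|x|\to\infty$,
\[
\E D(o,x)=|x|+\mu\log|x|+O(1),\qquad \sd D(o,x)=\sigma\sqrt{\log|x|}+O(1),
\]
and
\[
\frac{D(o,x)-|x|-\mu\log|x|}{\sqrt{\log|x|}}\ \stackrel{\rm d}{\to}\ {\rm N}(0,\sigma^2)\,.
\]
\end{thm}

In particular, the mean excess of the routes in \cite{AK} exceeds the optimal one asymptotically by a factor of at least $16/(3\pi)\approx1.7$.

\subsection{Logarithmic correlations}

\begin{thm}\label{t:field}
Let $K\ge2$ be fixed. Let $x_1,\dots,x_K$ be points, depending on $n$, with $|x_a|=n$ and $\langle x_a,x_b\rangle\ge0$ for all $a,b$.
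\begin{enumerate}
\item[\rm(i)] Uniformly in $n$, $x_1$ and $x_2$,
\[
\sd\big(D(o,x_1)-D(o,x_2)\big)=\sigma\sqrt{2\log(1+|x_1-x_2|)}+O(1)\,.
\]
\item[\rm(ii)] If $\log(1+|x_a-x_b|)/\log n\to\alpha_{ab}$ for all $a,b$ as $n\to\infty$, then
\[
\Big(\frac{D(o,x_a)-n-\mu\log n}{\sqrt{\log n}}\Big)_{a=1,\dots,K}
\]
converges in distribution to a centred Gaussian vector with covariances $\sigma^2(1-\alpha_{ab})$.
\end{enumerate}
\end{thm}

\subsection{Second-order limit for $\kappa\to\infty$}

It is shown in \cite{VGS} that $C^*-R^*\to0$ in probability and that $R^*$ has a Weibull limit. We identify the next two terms.

\begin{cor}\label{c:typ}
Let $\kappa\to\infty$ with $\lambda=\gamma\lambda_\ell$ fixed. Then
\[
\bigg(R^*,\ \frac{\gamma\,(C^*-R^*)-\frac{\mu}{2}\log\kappa}{\sqrt{\frac12\log\kappa}}\bigg)\ \stackrel{\rm d}{\to}\ (Z,W),
\]
where $Z$ and $W$ are independent, $\Pb(Z>r)=e^{-\lambda\pi r^2}$ and $W\sim{\rm N}(0,\sigma^2)$.
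\end{cor}

The proof of the theorems has three stages. We first introduce a minimal energy which is almost additive over dyadic scales, and prove a central limit theorem for it (Lemma~\ref{l:hom}). Next we show that the excess of a geodesic equals, up to a bounded error, the sum of two such energies, one for each endpoint (Lemma~\ref{l:ends}). Finally we split the energies of several geodesics into independent pieces (Lemma~\ref{l:dec}).

\section{Proof of Theorems~\ref{t:clt} and \ref{t:field}}\label{s:proof}

In this section it is convenient to take $\gamma=\pi$, so that the line process $\Pi$ has intensity measure $\Theta$. A random term is written as $O(1)$ if, for every $p<\infty$, its $L^p$-norm is bounded uniformly in all points, frames and scales involved. The letters $C$ and $c$ denote positive constants which may change from line to line.

\subsection{Levels and admissible functions}\label{s:lev}

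A \emph{frame} $f=(z,e)$ consists of a point $z$ and a unit vector $e$. It gives coordinates $t=\langle P-z,e\rangle$ and $y=\langle P-z,e^\perp\rangle$ to a point $P$. We identify the line $y=vt+b$ with $(v,b)$. Then
\begin{equation}\label{e:theta}
\Theta=(1+v^2)^{-3/2}\,dv\,db\,.
\end{equation}
By a \emph{line system} we mean a random locally finite subset of the $(v,b)$-plane which contains a Poisson process of intensity $1/3$. The two main examples are
\begin{itemize}
\item the Poisson process $\Phi$ with intensity $dv\,db$;
\item the union $\Pi_f$ of $\Pi$, written in the frame $f$, and an independent Poisson process of unit intensity on $\{|v|>1\}$.
\end{itemize}

For a scale $r>0$ and an integer $m\ge1$ we use the rescaled coordinates
\[
\tilde t=\frac tr,\qquad \tilde y=\frac{y}{m\sqrt r},\qquad \tilde v=\frac{v\sqrt r}{m},\qquad \tilde b=\frac{b}{m\sqrt r}\,.
\]
Consider the four squares which form $\{1\le|\tilde v|\le2,\ 1\le|\tilde b|\le2\}$, and the six sets
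\[
\big\{100\le\pm\tilde v\le200,\ \ u-0.1\le-\tilde b/\tilde v\le u+0.1\big\},\qquad u\in\{\tfrac12,\tfrac32,\tfrac52\}.
\]
Lines in these six sets cross the axis near $\tilde t=u$. We call them left, middle and right \emph{gates}, each of which may be ascending or descending. The \emph{level} $M(r)$ of a line system is the least $m$ for which all ten sets contain one of its lines. Each set has area at least $m^2$ in the $(v,b)$-plane, so
\begin{equation}\label{e:tail}
\Pb(M(r)>m)\le10\,e^{-m^2/3}.
\end{equation}

A continuous, piecewise linear function $y$ on the \emph{window} $[r,2r]$ is \emph{admissible} if its graph runs along lines of the system and
\[
|y|\le6M(r)\sqrt r,\qquad |y'|\le200M(r)/\sqrt r\,.
\]
Its \emph{energy} $\frac12\int y'^2\,dt$ is then at most $C_0M(r)^2$, where $C_0=2\cdot10^4$. The box
\[
\Lambda(r,m)=\{|\tilde v|\le200,\ |\tilde b|\le520\}
\]
increases with $m$ and contains the ten sets. For $m=M(r)$ it also contains every line used by an admissible function.

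We write $M_i=M(2^i)$ and call $[2^i,2^{i+1}]$ window $i$. For integers $0\le j<k$, let $d(j,k)$ be the minimal energy of a continuous function on $[2^j,2^k]$ which is admissible on each of the windows $j,\dots,k-1$. There are only finitely many such functions. One of them is the envelope
\[
U(t)=\min\{vt+b:\ (v,b)\text{ belongs to the system},\ v>0,\ b>0\}.
\]
Indeed, the square $[1,2]^2$ gives $0<U\le6M(r)\sqrt r$ on $[r,2r]$, and $0<U'(t)\le U(t)/t$.

\subsection{Some auxiliary results on the minimal energy}

\begin{lem}\label{l:splice}
If $y_1$ and $y_2$ are admissible on a window, then some admissible function on this window starts at the initial point of $y_1$ and ends at the final point of $y_2$. Consequently, for $j<k<l$,
\begin{equation}\label{e:add}
0\le d(j,l)-d(j,k)-d(k,l)\le C_0(M_{k-1}^2+M_k^2)\,.
\end{equation}
\end{lem}

\begin{proof}
If the graphs meet, we change from $y_1$ to $y_2$ at a common point. Otherwise suppose that $y_1<y_2$. An ascending middle gate traverses the band $|\tilde y|\le6$ inside the window. It therefore contains a segment leading forwards from the graph of $y_1$ to that of $y_2$, and we follow this segment. If $y_1>y_2$, we use a descending gate.

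The lower bound in \eqref{e:add} follows by restriction. For the upper bound, pass from a minimizer for $d(j,k)$ to $U$ in window $k-1$, and from $U$ to a minimizer for $d(k,l)$ in window $k$.
\end{proof}

We call the operation in this lemma \emph{splicing}. The next lemma says that $d(j,k)$ hardly changes if the lines are modified mainly near the ends of the range of scales.

\begin{lem}\label{l:stab}
Let $\mathcal L,\mathcal L'$ be line systems with minimal energies $d,d'$. For $j\le i<k$ put $\Delta_i=\min\{i-j,k-1-i\}$. Suppose that for all such $i$ and all $m\ge1$
\begin{equation}\label{e:stab}
\E\,\#\big((\mathcal L\,\triangle\,\mathcal L')\cap\Lambda(2^i,m)\big)\le A\,m^4\,2^{-\Delta_i/8}.
\end{equation}
Then $d(j,k)-d'(j,k)=O(1)$, with bounds that depend only on $A$ and $p$.
\end{lem}

\begin{proof}
Call a window $i\in[j,k)$ \emph{disturbed} if the systems differ in $\Lambda(2^i,M_i)$. On an undisturbed window they have the same level and the same admissible functions.

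Take a minimizer $y$ for $\mathcal L$ and modify it as follows. Use the envelope of $\mathcal L'$ on disturbed windows and on windows with two disturbed neighbours. Splice between $y$ and this envelope on undisturbed windows with exactly one disturbed neighbour. The result is admissible for $\mathcal L'$. Exchanging the roles of the systems, we obtain
\[
|d(j,k)-d'(j,k)|\le C_0\sum_{i\text{ disturbed}}\ \sum_{|h-i|\le1}(M_h^2+M_h'^2)\,.
\]
By \eqref{e:tail} and \eqref{e:stab} with $m=\lceil2^{\Delta_i/64}\rceil$, window $i$ is disturbed with probability at most $C2^{-\Delta_i/16}$. By the Cauchy--Schwarz inequality, the $L^p$-norm of the $i$-th term is at most $C2^{-\Delta_i/(32p)}$. These bounds have a bounded sum.
\end{proof}

\subsection{The scale invariant model}

In this subsection the line system is $\Phi$, and $X_N=d(0,N)$. For $u>0$, the map $(t,y)\mapsto(ut,\sqrt u\,y)$ preserves energies and the law of $\Phi$. Thus $d(j,k)$ has the law of $X_{k-j}$.

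\begin{lem}\label{l:hom}
There are constants $\mu_0\ge(\log2)/(4\pi)$ and $\sigma_0>0$ such that
\[
\E X_N=\mu_0N+O(1),\qquad \sd X_N=\sigma_0\sqrt N+O(1),\qquad \frac{X_N-\mu_0N}{\sqrt N}\stackrel{\rm d}{\to}{\rm N}(0,\sigma_0^2)\,.
\]
\end{lem}

\begin{proof}
\emph{Mean.} By \eqref{e:add}, $\E X_N$ is superadditive and $\E X_N+C$ is subadditive. Fekete's lemma gives $\E X_N=\mu_0N+O(1)$ for some finite $\mu_0$. Along a line $y=vt+b$ we have the Hardy-type identity
\[
\frac{v^2}{2}=\frac14\Big(v^2+\frac{b^2}{t^2}\Big)+\frac{d}{dt}\,\frac{y^2}{4t}\,.
\]
Since $|y(1)|\le6M_0$ for admissible $y$, it follows that
\[
X_N\ge\frac14\int_1^{2^N}\min_{(v,b)\in\Phi}\Big(v^2+\frac{b^2}{t^2}\Big)\,dt-9M_0^2\,.
\]
The ellipse $\{v^2+b^2/t^2\le u\}$ has area $\pi tu$, so the minimum has mean $1/(\pi t)$. Hence $\mu_0\ge(\log2)/(4\pi)$.

\emph{Independent blocks.} Let $N=N_1+\dots+N_Q$, and cut $[0,N)$ into consecutive blocks of these lengths. For a block $[j,k)$, keep the points of $\Phi$ in the cone $\{2^j\le|b/v|<2^k\}$. Outside this cone use an independent copy of $\Phi$, a different one for each block. The cones are disjoint, so we obtain independent copies of $\Phi$. The part of $\Lambda(2^i,m)$ outside the cone has area at most $Cm^22^{-\Delta_i}$. Lemma~\ref{l:stab} and \eqref{e:add} thus give independent variables $X^{(q)}$ with the laws of $X_{N_q}$ such that
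\begin{equation}\label{e:blocks}
\big\|X_N-X^{(1)}-\dots-X^{(Q)}\big\|_4\le CQ\,,
\end{equation}
where $C$ is an absolute constant.

\emph{Variance.} Put $s_N=\sd X_N$. By \eqref{e:blocks},
\[
\big|s_{N+N'}-(s_N^2+s_{N'}^2)^{1/2}\big|\le C\,.
\]
Taking $N'=N$ and iterating, we see that $S(N)=\lim_{i\to\infty}2^{-i/2}s_{2^iN}$ exists and that $|S(N)-s_N|\le C$. The same inequality shows that $S^2$ is additive. Therefore $s_N=\sigma_0\sqrt N+O(1)$ with $\sigma_0=S(1)$.

\emph{Positivity of $\sigma_0$.} Fix an integer $g\ge1$. For $1\le j\le N-g-1$ consider a line $\ell$ in the rectangle
\[
R_j=\big\{(v,b):\ 2^{(j+g)/2}v\in[\tfrac12,1],\ \ 2^{-j/2}b\in[\tfrac12,1]\big\}.
\]
Let $d^\ell$ be the minimal energy for $\Phi\cup\{\ell\}$. The line $\ell$ is itself admissible on the windows $j,\dots,j+g-1$, and so $d^\ell(j,j+g)\le1/2$.

If $\ell\in\Lambda(2^i,m)$, then $m\ge c2^{(j-i)/2}$ and $m\ge c2^{(i-j-g)/2}$. Hence Lemma~\ref{l:stab} applies to $\Phi$ and $\Phi\cup\{\ell\}$ on each of the ranges $[0,j)$ and $[j+g,N)$. Together with \eqref{e:add} this yields
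\[
\E d^\ell(0,N)\le\mu_0(N-g)+C\le\E X_N-\mu_0g+C,
\]
where $C$ does not depend on $g$, $j$, $\ell$ or $N$. As $\mu_0>0$, we can fix $g$ so that the right-hand side is at most $\E X_N-1$. The rectangles $R_j$ with even $j$ have disjoint interiors and area $2^{-g/2}/4$. Now \eqref{e:fock} gives $s_N^2\ge cN$ for large $N$.

\emph{Normal limit.} Let $\tau_N=\|X_N-\E X_N\|_4$. Applying \eqref{e:blocks} to two halves gives
\[
\tau_N\le2^{1/4}\max\{\tau_{\lfloor N/2\rfloor},\tau_{\lceil N/2\rceil}\}+C\sqrt N\,.
\]
Since $2^{1/4}<2^{1/2}$, induction shows that $\tau_N\le C\sqrt N$. Now use \eqref{e:blocks} with $Q=\lfloor N^{1/4}\rfloor$ blocks whose lengths differ by at most one. The error is $o(\sqrt N)$. The variances of the blocks add up to $\sigma_0^2N+o(N)$, and their fourth central moments to at most $CN^2/Q$. Lyapunov's theorem completes the proof.
\end{proof}

\subsection{Shortest path length vs.\ minimal energy}

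Given a frame $f=(z,e)$, levels now refer to $\Pi_f$, and its minimal energy is denoted by $d_f$. We call the window $[r,2r]$ \emph{good} if $200M(r)\le\sqrt r$. In that case $\Lambda(r,M(r))\subset\{|v|\le1\}$, so all gates and admissible functions use lines of $\Pi$ only. Let $J$ be the least index such that all windows $i\ge J$ are good. By \eqref{e:tail},
\begin{equation}\label{e:J}
\Pb(J>i)\le C\exp(-c2^i)\,.
\end{equation}
We consider deterministic points $x,x'$ with
\begin{equation}\label{e:pos}
|t(x)|\le\frac r8,\qquad |y(x)|\le\frac{\sqrt r}{2},\qquad t(x')\ge3r,\qquad |y(x')|\le\frac{t(x')}{\sqrt r}\,.
\end{equation}

\begin{lem}\label{l:window}
Suppose that \eqref{e:pos} holds and that $[r,2r]$ is good. Then every geodesic from $\hat x$ to $\hat x'$ consists of an arc in $\{t<r\}$, followed by the graph of an admissible function on $[r,2r]$, followed by an arc in $\{t>2r\}$.
\end{lem}

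This is the geometric core of the paper, and it is proved in Appendix~\ref{a:win}.

Let $\Gamma$ be a geodesic from $\hat x$ to $\hat x'$. For $P\in\Gamma$, let $E_f(P)$ be the length of $\Gamma$ up to $P$ minus $t(P)$. This quantity is nondecreasing along $\Gamma$. Along the graph of a function $y$ it increases by $\int(\sqrt{1+y'^2}-1)\,dt$, where
\begin{equation}\label{e:taylor}
v^2/2-v^4/8\le\sqrt{1+v^2}-1\le v^2/2\,.
\end{equation}
Let $P_i$ be the first point of $\Gamma$ with $t\ge2^i$, or the last point of $\Gamma$ if there is none. The variable $\rho_z=O(1)$ below is defined in Lemma~\ref{l:crude}.

\begin{lem}\label{l:cross}
Let \eqref{e:pos} hold for $r=2^j,\dots,2^{k-1}$, and let $|x'-z|\le2^{k+4}$. Then
\begin{gather}
|E_f(P_i)|\le C\max\{\rho_z,2^J,2^i\}\qquad(j\le i\le k),\label{e:rough}\\
E_f(P_k)-E_f(P_j)=d_f(j,k)+O(1)\,.\label{e:cross}
\end{gather}
\end{lem}

\begin{proof}
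Put $i'=\max\{i,J\}$. If $i'<k$, then $P_{i'}$ is within distance $C2^{i'}$ of $z$ by Lemma~\ref{l:window}. Otherwise this is true of $x'$. In both cases Lemma~\ref{l:crude} gives \eqref{e:rough}.

Let $j'=\min\{\max\{j,J\},k\}$. If $j'>j$, then $E_f(P_{j'})-E_f(P_j)$, the energy $d_f(j,j')$ and the error in \eqref{e:add} caused by cutting at $j'$ are all bounded by
\[
C\max\{\rho_z,2^J\}+C\sum_{i=0}^{J}M_i^2\,.
\]
This is $O(1)$ by \eqref{e:tail} and \eqref{e:J}. It remains to treat the range $[j',k)$ when $j'<k$.

On this range $\Gamma$ is the graph of an admissible function. Hence, by \eqref{e:taylor},
\[
E_f(P_k)-E_f(P_{j'})\ge d_f(j',k)-C\sum_{i\ge0}2^{-i}M_i^4\,.
\]
Conversely, splice from $\Gamma$ to a minimizer for $d_f(j',k)$ in window $j'$, and back to $\Gamma$ in window $k-1$. The resulting path lies in the edge set and cannot be shorter than $\Gamma$. Therefore
\[
E_f(P_k)-E_f(P_{j'})\le d_f(j',k)+C_0(M_{j'}^2+M_{k-1}^2)\,.
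\]
This bound is trivially true if $k-j'=1$. Since $M_{j'}\le M_j+2^{J/2}$, both error terms are $O(1)$.
\end{proof}

\begin{lem}\label{l:ends}
Let $x=ne$ with $|e|=1$ and $n\ge4$, and let $N=\lfloor\log_2n\rfloor-1$. For the frames $f=(o,e)$ and $f^*=(x,-e)$,
\[
D(o,x)=n+d_f(0,N)+d_{f^*}(0,N)+O(1)\,.
\]
\end{lem}

\begin{proof}
Apply Lemma~\ref{l:cross} to a geodesic $\Gamma$ from $\hat o$ to $\hat x$ in the frame $f$, and to its reversal in the frame $f^*$. This gives $E_f(P_N)=d_f(0,N)+O(1)$ and $E_{f^*}(P_N^*)=d_{f^*}(0,N)+O(1)$.

Note that $n/4<2^N\le n/2$, and that \eqref{e:pos} holds for $r=n/4$ in both frames. Suppose that $[n/4,n/2]$ is good in both. Then Lemma~\ref{l:window} describes the whole arc between $P_N$ and $P_N^*$, and we get
\[
0\le c(\hat o,\hat x)-n-E_f(P_N)-E_{f^*}(P_N^*)\le C_0\big(M(n/4)^2+M^*(n/4)^2\big),
\]
where $M^*$ is the level in $f^*$. The complementary event has probability at most $Ce^{-cn}$, and on it the middle expression has absolute value at most $C\max\{\rho_o,n\}$. Finally, $|\hat o|$ and $|x-\hat x|$ are $O(1)$.
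\end{proof}

The next lemma shows that nearby frames have essentially the same minimal energy.

\begin{lem}\label{l:frame}
Let $f=(z,e)$ and $f'=(z',e')$ satisfy $|z-z'|\le2^{j/2}$ and $|e-e'|\le2^{-k/2}$. Then $d_f(j,k)=d_{f'}(j,k)+O(1)$.
\end{lem}

\begin{proof}
By \eqref{e:add} we may discard ten windows at each end. We may thus assume that $j\ge10$, $|z-z'|\le2^{j/2}/32$ and $|e-e'|\le2^{-k/2}/32$. The points $x=z$ and $x'=z+2^{k+3}e$ then satisfy \eqref{e:pos} in both frames for $r=2^{j-1},\dots,2^k$. We apply Lemma~\ref{l:cross} to one geodesic in both frames, marking quantities which belong to $f'$ by a prime. By \eqref{e:cross} it suffices to show that
\begin{equation}\label{e:shift}
E_f(P_i)-E_{f'}(P_i')=\langle z-z',e'\rangle+O(1)\qquad\text{for }i\in\{j,k\}.
\end{equation}
The event $\max\{J,J'\}\ge i$ contributes $O(1)$, by \eqref{e:J} and \eqref{e:rough}. Outside this event $t(P_i)=2^i$ and $|y(P_i)|\le6M_i2^{i/2}$. Moreover,
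\[
E_f(P_i)-E_{f'}(P_i)=t'(P_i)-t(P_i)=\langle z-z',e'\rangle+\langle P_i-z,e'-e\rangle\,.
\]
The last term has absolute value at most $2^{i-1}|e-e'|^2+6M_i2^{i/2}|e-e'|\le M_i$. In particular, $P_i$ lies in window $i-1$ or $i$ of the frame $f'$. Lemma~\ref{l:window} gives $|E_{f'}(P_i)-E_{f'}(P_i')|\le C_0(M_{i-1}'^2+M_i'^2)$, and \eqref{e:shift} follows.
\end{proof}

\subsection{Decomposition into independent pieces}

In this subsection constants may depend on $K$, and $K=1$ is allowed.

\begin{lem}\label{l:dec}
Let $x_1,\dots,x_K$ satisfy $|x_a|=n\ge4$ and $\langle x_a,x_b\rangle\ge0$. On an extended probability space there is a family of at most $C$ independent variables $Y_q$, with the laws of $X_{N_q}$, and there are deterministic index sets $\mathcal Q_1,\dots,\mathcal Q_K$, such that for all $a,b$
\begin{align}
D(o,x_a)&=n+\sum_{q\in\mathcal Q_a}Y_q+O(1),\label{e:dec}\\
\sum_{q\in\mathcal Q_a\cap\mathcal Q_b}N_q&=2\log_2\frac{n}{1+|x_a-x_b|}+O(1)\,.\label{e:share}
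\end{align}
\end{lem}

\begin{proof}
\emph{The pieces.} Write $x_a=ne_a$ and $w_{ab}=|x_a-x_b|$. We call $(o,e_a)$ the near frame and $(x_a,-e_a)$ the far frame of $x_a$. Let $N$ be as in Lemma~\ref{l:ends}. Cut $[0,N)$ into intervals at those of the integers $\lfloor2\log_2(n/w_{ab})\rfloor$ and $\lceil2\log_2w_{ab}\rceil$ which lie in $(0,N)$.

For a resulting interval $I=[j,k)$, link the near frames of $x_a$ and $x_b$ if $w_{ab}/n\le2^{-k/2}$. Link their far frames if $w_{ab}\le2^{j/2}$. In the second case we also have $w_{ab}/n\le2^{-k/2}$, so Lemma~\ref{l:frame} applies to any two linked frames. By the choice of the cuts, frames which are not linked satisfy
\begin{equation}\label{e:sep}
w_{ab}/n\ge2^{-(j+1)/2}\quad\text{(near frames)},\qquad w_{ab}\ge2^{(k-1)/2}\quad\text{(far frames)}.
\end{equation}
Choose one frame $f$ from each connected component of near frames and of far frames. Call $q=(f,I)$ a \emph{piece}, and put $N_q=k-j$. Let $\mathcal Q_a$ consist of the pieces whose component contains a frame of $x_a$. By \eqref{e:add} and Lemmas~\ref{l:ends} and~\ref{l:frame}, formula \eqref{e:dec} holds with $d_f(j,k)$ in place of $Y_q$.

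Frames in one component satisfy the linking condition up to a factor $K$. With $w=\max\{w_{ab},1\}$, the near and the far pieces common to $x_a$ and $x_b$ therefore have total lengths
\[
\min\{N,2\log_2(n/w)\}+O(1)\qquad\text{and}\qquad\max\{N-2\log_2w,0\}+O(1)\,.
\]
Their sum is $2\log_2(n/w)+O(1)$, which proves \eqref{e:share}.

\emph{Overlap of boxes.} Regard the boxes $\Lambda_f(r,m)$ of the various frames as sets of lines in the plane. Let $(f,I)$ and $(f',I')$ be different pieces, let $i\in I=[j,k)$ and $i'\in I'$, and put $\Delta=\min\{i-j,k-1-i\}$. We claim that
\begin{equation}\label{e:over}
\Theta\big(\Lambda_f(2^i,m)\cap\Lambda_{f'}(2^{i'},m)\big)\le Cm^3\min\{2^{-|i-i'|/2},\,2^{-\Delta/4}\}\,.
\end{equation}
A line in $\Lambda_f(r,m)$ makes an angle of at most $200m/\sqrt r$ with the axis of $f$, and passes within $520m\sqrt r$ of its origin. Using the angle condition of the larger scale and the distance condition of the smaller one, we bound the left-hand side by $Cm^22^{-|i-i'|/2}$. This proves \eqref{e:over} unless $I=I'$ and $|i-i'|\le\Delta/2$. In the remaining case $i,i'\in[j+\Delta/2,k-\Delta/2]$, and there are three possibilities.
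\begin{itemize}
\item Both frames are near frames. By \eqref{e:sep}, the two angle conditions are incompatible unless $m\ge c2^{\Delta/4}$.
\item Both are far frames, say of $x_a$ and $x_b$. By \eqref{e:sep}, a line in both boxes passes within $Cm2^{-\Delta/4}w_{ab}$ of $x_a$ and of $x_b$. It also makes an angle of at most $Cm2^{-\Delta/4}$ with $e_a$. The line through $x_a$ and $x_b$ makes an angle of at least $\pi/4$ with $e_a$, so again $m\ge c2^{\Delta/4}$.
\item One is near and one is far. The lines meeting two discs of radii $\varrho,\varrho'$ with centres at distance $n$ have measure at most $4\pi\varrho\varrho'/n$. This gives the bound $Cm^22^{(i+i')/2}/n\le Cm^22^{-\Delta/2}$.
\end{itemize}
In the first two cases, the bound $Cm^2$ is at most $Cm^32^{-\Delta/4}$ whenever the intersection is nonempty. Thus \eqref{e:over} holds.

\emph{Independence.} The rank of a line for the piece $(f,I)$ is the least $m$ such that the line lies in $\bigcup_{i\in I}\Lambda_f(2^i,m)$. Assign each line of the plane to a piece for which its rank is smallest, breaking ties in a fixed order. For the piece $q=(f,I)$, keep the lines of $\Pi$ assigned to $q$, and add an independent Poisson process so that the total intensity in the frame $f$ is $dv\,db$. This is possible by \eqref{e:theta}. We obtain independent copies $\Phi_q$ of $\Phi$. Let $Y_q$ be the minimal energy of $\Phi_q$ on $I$.

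A line in $\Lambda_f(2^i,m)$ which is not assigned to $q$ lies in a box $\Lambda_{f'}(2^{i'},m)$ of another piece. Take the geometric mean of the two bounds in \eqref{e:over} and sum over $i'$ and the other pieces. This shows that such lines have $\Theta$-measure at most $Cm^32^{-\Delta/8}$. The other differences between $\Phi_q$ and $\Pi_f$ have intensity at most $Cv^2\,dv\,db$, and hence contribute at most $Cm^42^{-i}$ in $\Lambda_f(2^i,m)$. Since $i\ge\Delta$, Lemma~\ref{l:stab} gives $Y_q=d_f(j,k)+O(1)$.
\end{proof}

We can now prove both theorems. By Lemma~\ref{l:hom}, a sum of a bounded number of the $Y_q$ with total length $L$ has mean $\mu_0L+O(1)$. Its standard deviation is $\sigma_0\sqrt L+O(1)$, and this remains true if the terms carry signs. For $D(o,x_a)$ we have $L=2\log_2n+O(1)$. For $D(o,x_1)-D(o,x_2)$ the common pieces cancel, and $L=4\log_2(1+|x_1-x_2|)+O(1)$ by \eqref{e:share}.

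For the limit laws, pass to a subsequence along which the sets $\mathcal Q_a$ are constant and all ratios $N_q/\log n$ converge. The variables $(Y_q-\E Y_q)/\sqrt{\log n}$ then converge to independent, possibly degenerate, normal variables. By \eqref{e:share}, the limit covariance of the normalized $D(o,x_a)$ and $D(o,x_b)$ is $2\sigma_0^2(1-\alpha_{ab})/\log2$, whichever subsequence was chosen.

Returning to $\gamma=1$ multiplies all lengths by $\pi$. We obtain Theorems~\ref{t:clt} and~\ref{t:field} with
\begin{equation}\label{e:const}
\mu=\frac{2\pi\mu_0}{\log2}\ge\frac12,\qquad \sigma^2=\frac{2\pi^2\sigma_0^2}{\log2}>0\,,
\end{equation}
except for the bound $\mu\le\pi^2/8$, which is proved next.

\section{An explicit route and applications}\label{s:app}

\subsection{A zigzag route along separating lines}

\begin{lem}
We have $\mu_0\le(\pi/16)\log2$, that is, $\mu\le\pi^2/8$.
\end{lem}

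\begin{proof}
We use the lines of $\Phi$ which cross the positive axis. They are of the form $y=vt-a$ or $y=a'-wt$ with $v,w,a,a'>0$. For $s>0$ put
\[
F(s)=\min(vs+a),\qquad G(s)=\min(ws+a'),
\]
where the minima are taken over the first and the second family, respectively. These are independent copies of the concave envelope studied in \cite{K14}. Almost surely they have no common breakpoint. From $\Pb(F(s)>u)=e^{-u^2/(2s)}$ we get $\E F(s)=\sqrt{\pi s/2}$. Hence $\E F'(s)G'(s)=\pi/(8s)$ for almost all $s$.

For each $s$ take supporting lines $(v,a)$ of $F$ and $(w,a')$ of $G$ at $s$. Intersect the corresponding lines $y=vt-a$ and $y=a'-wt$. The point of intersection has
\[
t=\frac{a+a'}{v+w}=\frac{F(s)+G(s)}{v+w}-s\,.
\]
Between breakpoints this point is at rest. At a breakpoint of $G$ we let $(w,a')$ run through all supporting lines, and the point moves forwards along the line $y=vt-a$ of $\Phi$. At a breakpoint of $F$ it moves forwards along $y=a'-wt$. Its abscissa $t(s)$ is nondecreasing and has the law of $s\,t(1)$. Thus the point traces the graph of a function $\zeta$ on $(0,\infty)$ which runs along lines of $\Phi$.

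We check that $\zeta$ is admissible. If $s\le t$, then $a\le F(t)$, $a'\le G(t)$ and $-a\le y\le a'$. If $s\ge t$, then $vt\le F(t)$ and $wt\le G(t)$ by concavity, and $-wt\le y\le vt$. In both cases
\[
|\zeta(t)|\le\max\{F(t),G(t)\},\qquad |\zeta'(t)|\le v+w\le\big(F(t)+G(t)\big)/t\,.
\]
The two squares with $\tilde v\tilde b<0$ give $F,G\le6M(r)\sqrt r$ on $[r,2r]$. So $\zeta$ is admissible on every window.

To compute its energy, consider $H=vw(t+s)$. Between breakpoints, $dH=F'G'\,ds$. At a breakpoint of $G$, the quantities $s$ and $v$ are fixed and $H=v(F+G)-v^2(t+s)$, so $dH=-v^2dt=-\zeta'^2dt$. Breakpoints of $F$ are treated in the same way. Hence, for $S=2^N$,
\[
\int_{t(1)}^{t(S)}\zeta'^2\,dt=\int_1^SF'G'\,ds+H(1)-H(S)\le\int_1^SF'G'\,ds+H(1)\,.
\]
By scale invariance, the energy of $\zeta$ between $S$ and $t(S)$ has a law which does not depend on $S$. Thus $X_N\le\frac12\int_1^SF'G'\,ds+\eta_N$ for a tight sequence $\eta_N$. The first term is nonnegative and has mean $(\pi/16)N\log2$. Since $X_N/N\to\mu_0$ in probability, the claim follows.
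\end{proof}

\subsection{Proof of Corollary~\ref{c:typ}}

Let $L_o$ and $L_x$ be lines through $o$ and $x$ with uniform directions, independent of each other and of the PLT. Let $D^+(x)$ be the shortest path length from $o$ to $x$ after these lines have been added.

We first compare $D^+(x)$ with $D(o,x)$, in the normalization of Section~\ref{s:proof}. Adding lines can only decrease the levels, $J$ and $\rho_z$, and almost surely no two lines are parallel. So Lemma~\ref{l:ends} remains valid for the enlarged systems. Each added line lies in a given box $\Lambda(2^i,m)$ with probability at most $Cm2^{-i/2}$. Lemma~\ref{l:stab} therefore gives $D^+(x)=D(o,x)+O(1)$. In particular, the normal limit in Theorem~\ref{t:clt} also holds for $D^+(x)$.

By scaling it suffices to take $\gamma=1$ and $\lambda_\ell=1/\kappa$, and to show the assertion with $R^*/\sqrt\kappa$ in place of the first component and $\lambda=1$ in the limit. Let $\psi_\kappa(u)=(u-\frac\mu2\log\kappa)/(\frac12\log\kappa)^{1/2}$, and let $\phi\ge0$ be bounded and continuous. Discard the event that the nearest high-level component lies on $L_o$. Then apply \eqref{e:mecke}, first to the components and then to the lines. This gives
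\[
\E\,\phi\Big(\frac{R^*}{\sqrt\kappa},\psi_\kappa(C^*-R^*)\Big)\ge\int_{\R^2}\E\Big[\phi\big(|u|,\psi_\kappa(D^+(x)-|x|)\big)\,e^{-V(x)/\kappa}\Big]\,du\,.
\]
Here $x=\sqrt\kappa\,u$, and $V(x)$ is the length of $T_1^{(1)}\cup L_o\cup L_x$ in the disc $B(o,|x|)$.

Fix $u\ne o$. Then $V(x)/\kappa\to\pi|u|^2$ in probability by the ergodic theorem, and $\psi_\kappa(D^+(x)-|x|)\stackrel{\rm d}{\to}W$. By Fatou's lemma, the lower limit of the left-hand side is at least
\[
\int_{\R^2}e^{-\pi|u|^2}\,\E\phi(|u|,W)\,du=\E\phi(Z,W)\,.
\]
Applying this also to $\sup\phi-\phi$ proves the corollary.\qed

\subsection{Some extensions}

The constants $\mu$ and $\sigma$ also describe anisotropic road systems. Only the density of lines in the direction of travel matters.

\begin{cor}
Let the Poisson line process have intensity measure $\pi^{-1}h(\theta)\,dp\,d\theta$, where $h$ is positive, $\pi$-periodic and Lipschitz continuous. If $x$ tends to infinity in the direction $\theta_0$, then the three limit relations of Theorem~\ref{t:clt} hold with $\mu/h(\theta_0)$ and $\sigma/h(\theta_0)$ in place of $\mu$ and $\sigma$.
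\end{cor}

\begin{proof}
After a dilation the intensity measure is $(h(\theta)/h(\theta_0))\Theta$. It lies between two constant multiples of $\Theta$. Hence Lemmas~\ref{l:splice}, \ref{l:stab}, \ref{l:window}--\ref{l:ends} and~\ref{l:crude}, as well as \eqref{e:over}, hold as before, with another positive number in place of $1/3$.

In both frames of Lemma~\ref{l:ends} the density with respect to $dv\,db$ is $1+O(|v|)$. In the last step of the proof of Lemma~\ref{l:dec}, with $K=1$, we now thin the process independently where this density exceeds $1$, and add lines where it is smaller. This changes on average at most $Cm^32^{-i/2}$ lines in $\Lambda(2^i,m)$, which is within \eqref{e:stab}.
\end{proof}

\section{Conclusion and Outlook}\label{s:con}

A shortest path in a PLT pays a roughly independent cost at each dyadic distance from either endpoint. This explains the logarithmic mean and variance, the normal limit, and the logarithmic correlations between destinations. For network planning, Corollary~\ref{c:typ} adds a deterministic correction and a Gaussian error term to the Weibull approximation of \cite{VGS}.

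The exact values of $\mu$ and $\sigma$ remain open. By \eqref{e:const}, both can be estimated by simulating $X_N$, which typically involves $O(N)$ lines and corresponds to a distance of order $2^N$. It would also be of interest to find the maximum of the field in Theorem~\ref{t:field}, and to compute the traffic flows of \cite{K11,K14} for true geodesics. Our arguments rely on complete lines, and they say nothing about fluctuations in Voronoi or Delaunay tessellations.

\appendix

\section{Some mathematical background}

We use two standard facts on Poisson processes, see Theorems~4.1 and~18.6 in \cite{LP}. The second is the first term of the Fock space expansion of the variance.

\begin{thm}
Let $\eta$ be a Poisson process with a diffuse $\sigma$-finite intensity measure $\nu$. For measurable $g\ge0$ and square integrable $Y=Y(\eta)$,
\begin{align}
\E\sum_{\ell\in\eta}g(\ell,\eta)&=\int\E\,g(\ell,\eta\cup\{\ell\})\,\nu(d\ell),\label{e:mecke}\\
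\operatorname{Var}Y&\ge\int\Big(\E\big[Y(\eta\cup\{\ell\})-Y(\eta)\big]\Big)^2\nu(d\ell)\,.\label{e:fock}
\end{align}
\end{thm}

We also need a rough bound on path lengths.

\begin{lem}\label{l:crude}
For each $z\in\R^2$ there is a random variable $\rho_z\ge1$, with an exponential tail that does not depend on $z$, such that for all $x,x'\in\R^2$
\[
|\hat x-z|+c(\hat x,\hat x')\le C\max\{\rho_z,|x-z|,|x'-z|\}\,.
\]
\end{lem}

\begin{proof}
For an integer $R\ge1$ consider the lines at distance between $R$ and $2R$ from $z$ whose outer normal is within angle $0.1$ of a given coordinate half-axis. This defines four sets of lines, each of $\Theta$-measure $0.2R$. Let $\rho_z$ be the least integer such that all four sets contain a line of $\Pi$ for every $R\ge\rho_z$. Its tail is exponential.

For $R\ge\max\{\rho_z,|x-z|,|x'-z|\}$, four such lines bound a convex quadrilateral which contains $B(z,R)$ and is contained in $B(z,4R)$. It contains $\hat x$ and $\hat x'$, because no line strictly separates these points from $x$ and $x'$. Each of them is joined to the boundary along its own line, and the boundary has length at most $8\pi R$.
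\end{proof}

\section{Proof of Lemma~\ref{l:window}}\label{a:win}

The argument is deterministic. We consider a locally finite set of lines, no two of which are parallel. A segment is the unique shortest curve between its endpoints. This has the following well-known consequence:
\begin{equation}\label{e:once}
\text{a geodesic meets each line of the arrangement in a connected set.}
\end{equation}

Let $\Gamma:[0,L]\to\R^2$ be a geodesic parametrized by length. As in Hopf's proof of the theorem of turning tangents \cite{Hopf}, we use the directions of chords. On the convex set $\{0\le s<s'\le L\}$, the direction of $\Gamma(s')-\Gamma(s)$ has a continuous real-valued lift $\psi(s,s')$. Let $0=s_0<\dots<s_k=L$ be the subdivision of $\Gamma$ into maximal segments. On the $i$-th segment $\psi$ has a constant value $\theta_i$, the \emph{lifted direction}, and $0<|\theta_{i+1}-\theta_i|<\pi$.

\begin{thm}[Maximum principle]\label{t:max}
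Let $g\ni\Gamma(0)$ and $g'\ni\Gamma(L)$ be lines of the arrangement which make angles $\alpha,\alpha'\in(0,\pi/2)$ with the $t$-axis. Suppose that $\Gamma(s)$ is strictly below $g$ for $s>0$ and strictly above $g'$ for $s<L$. If $|\psi(0,L)|<\pi/2$, then $\theta_i\le\max\{\alpha,\alpha'\}$ for all $i$.
\end{thm}

\begin{proof}
Put $\theta_0=\alpha$ and $\theta_{k+1}=\alpha'$. By the assumptions and continuity,
\[
\psi(0,s)\in(\theta_0-\pi,\theta_0),\qquad \psi(s,L)\in(\theta_{k+1}-\pi,\theta_{k+1})\,.
\]
In particular $\theta_1<\theta_0$ and $\theta_k<\theta_{k+1}$.

Let $1\le h<k$. By \eqref{e:once}, $\Gamma$ does not return to the line of its $h$-th segment. Hence $s\mapsto\psi(s_h,s)$ starts at $\theta_{h+1}$ and avoids $\theta_h+\pi\mathbb Z$. Likewise, $s\mapsto\psi(s,s_h)$ equals $\theta_h$ near $s_h$ and avoids $\theta_{h+1}+\pi\mathbb Z$. It follows that $|\psi(s,s_h)-\theta_{h+1}|<\pi$ for $s<s_h$. If $\theta_{h+1}<\theta_h$, it also follows that
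\[
\psi(s_h,s)\in(\theta_h-\pi,\theta_h)\quad(s>s_h),\qquad \psi(s,s_h)>\theta_{h+1}\quad(s<s_h)\,.
\]
The first of these relations holds for $h=0$ as well. Consequently, whenever $0\le j<k$ and $\theta_{j+1}<\theta_j$,
\begin{align}
&\theta_h>\theta_j-2\pi&&\text{for }j<h\le k,\label{e:b1}\\
&\theta_{i+1}<\psi(s_j,s_i)<\theta_j&&\text{for }j<i<k\text{ with }\theta_{i+1}<\theta_i\,.\label{e:b2}
\end{align}

Suppose now that the largest lifted direction $\theta_i$ exceeds both $\theta_0$ and $\theta_{k+1}$. Then $1<i<k$, and $\theta_{i-1},\theta_{i+1}\in(\theta_i-\pi,\theta_i)$. Reversing $\Gamma$ and rotating the plane by $\pi$ preserves the assumptions and reverses the sequence $(\theta_h)$. So we may assume that $\theta_{i-1}\le\beta$, where $\beta=\theta_{i+1}$.

By \eqref{e:b2} with $j=0$ we have $\theta_0>\beta$. Let $j$ be the largest index below $i$ with $\theta_j>\beta$. Then $j\le i-2$ and $\theta_{j+1}\le\beta<\theta_j$, so \eqref{e:b2} applies. Moreover $\theta_j\ne\theta_i$. For $j=0$ this is our assumption, and for $j\ge1$ the two segments lie on different lines by \eqref{e:once}, which are not parallel. Thus
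\[
\beta<\psi(s_j,s_i)<\theta_j<\theta_i<\beta+\pi\,.
\]
Let $u$ and $u'$ be the unit vectors with directions $\theta_j$ and $\beta$. Then $\Gamma(s_i)-\Gamma(s_j)=au+a'u'$ with $a,a'>0$. We can therefore go from $\Gamma(s_j)$ to $\Gamma(s_i)$ along two lines of the arrangement: first the line of the $j$-th segment (or $g$ if $j=0$), and then the line of the $(i+1)$-th segment. This path has length $a+a'$.

Let $\omega$ be the vector with $\langle\omega,u\rangle=\langle\omega,u'\rangle=1$. Its scalar product with a unit vector is at most $1$ if the direction of that vector lies outside $(\beta,\theta_j)$ modulo $2\pi$. It is strictly less than $1$ if the direction lies outside $[\beta,\theta_j]$. By \eqref{e:b1} and the choice of $j$, we have $\theta_h\in(\theta_j-2\pi,\beta]$ for $j<h<i$, while $\theta_i\in(\theta_j,\beta+\pi)$. Hence
\[
s_i-s_j>\langle\omega,\Gamma(s_i)-\Gamma(s_j)\rangle=a+a'\,.
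\]
This contradicts the fact that $\Gamma$ is a geodesic.
\end{proof}

We now turn to Lemma~\ref{l:window}. Positions are described in the rescaled coordinates of Section~\ref{s:lev} with $m=M(r)$, whereas angles and lengths are the original ones. Since the window is good, each of the ten sets contains a line of $\Pi$. Let $\Gamma$ be a geodesic from $\hat x$ to $\hat x'$.

\step{Confinement.} Take a line from the square $[1,2]^2$ and one from $[-2,-1]^2$. The \emph{corridor} is the closed region below the first and above the second. By \eqref{e:pos}, the points $x$ and $x'$ lie in its interior. So it contains $\hat x$ and $\hat x'$, and by \eqref{e:once} it contains all of $\Gamma$. In the corridor,
\[
|\tilde y|\le2+2\max\{\tilde t,0\}\,.
\]
In particular, $|\tilde y|\le6$ over the window.

\step{Passing the gates.} Consider a gate which crosses the axis at $\tilde t=u\le2.6$. Its height exceeds the above bound in absolute value whenever $|\tilde t-u|>0.08$. Hence points of the corridor on or to the left of the gate have $\tilde t\le u+0.08$. Those on or to the right of it have $\tilde t\ge u-0.08$.

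Choose an ascending and a descending left gate, and likewise two right gates. By \eqref{e:pos}, $x$ is strictly to the left and $x'$ strictly to the right of all four. The same is true of $\hat x$ and $\hat x'$ in the weak sense, so $\Gamma$ meets all four gates. Let $s_-$ be the last time at which $\Gamma$ is on one of the left gates, and $s_+$ the first time at which it is on one of the right gates. By \eqref{e:once},
\[
\tilde t\le0.68\ \text{ on }\Gamma[0,s_-],\qquad \tilde t\ge2.32\ \text{ on }\Gamma[s_+,L]\,.
\]
After leaving a left gate, $\Gamma$ stays strictly to its right. Before reaching a right gate, it stays strictly to its left.

\step{Bound on the slopes.} All chords from $\Gamma[0,s_-]$ to $\Gamma[s_+,L]$ have a positive $t$-component. We can therefore choose the lift so that $|\psi|<\pi/2$ on $[0,s_-]\times[s_+,L]$. Theorem~\ref{t:max} applies to the arc from the last point on the ascending left gate to the first point on the ascending right gate. Its mirror image applies to the corresponding arc between the descending gates. Both arcs contain $\Gamma[s_-,s_+]$, on which all lifted directions thus satisfy
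\[
|\theta_i|\le\arctan\big(200M(r)/\sqrt r\,\big)\,.
\]
So $\Gamma[s_-,s_+]$ is the graph of a function whose domain contains $[r,2r]$ in its interior, and this function is admissible on the window. The lemma is proved.\qed

\begin{thebibliography}{99}
\bibitem{AK} Aldous, D.J. and Kendall, W.S. (2008). Short-length routes in low-cost networks via Poisson line patterns. \emph{Adv. Appl. Probab.} {\bf 40}, 1--21.
\bibitem{AB} Armstrong, S. and Bou-Rabee, A. (2026). Fluctuation bounds for rotationally invariant first-passage percolation. arXiv:2610.42124.
\bibitem{BSS} Basu, R., Sidoravicius, V. and Sly, A. (2026). Rotationally invariant first passage percolation: breaking the $n/\log n$ variance barrier. arXiv:2604.01214.
\bibitem{CDD} Chetlur, V.V., Dhillon, H.S. and Dettmann, C.P. Shortest path distance in Manhattan Poisson line Cox process. arXiv:1811.11332.
\bibitem{EH} Eppstein, D. and Hart, D. (1999). Shortest paths in an arrangement with $k$ line orientations. \emph{Proc. 10th ACM-SIAM Symp. Discrete Algorithms}, 310--316.
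\bibitem{GJH} Ghatak, G., Jhawar, S.K. and Haenggi, M. Line-constrained nearest-neighbor distance distributions and two-turn bounds for Poisson line Cox processes. arXiv:2411.16441.
\bibitem{Hopf} Hopf, H. (1935). \"Uber die Drehung der Tangenten und Sehnen ebener Kurven. \emph{Compositio Math.} {\bf 2}, 50--62.
\bibitem{KV} Kavitha, T. and Varadarajan, K. (2003). On shortest paths in line arrangements. \emph{Proc. 15th Canadian Conf. Computational Geometry}.
\bibitem{K11} Kendall, W.S. (2011). Geodesics and flows in a Poissonian city. \emph{Ann. Appl. Probab.} {\bf 21}, 801--842.
\bibitem{K14} Kendall, W.S. (2014). Return to the Poissonian city. \emph{J. Appl. Probab.} {\bf 51A}, 297--309.
\bibitem{LP} Last, G. and Penrose, M. (2017). \emph{Lectures on the Poisson Process}. Cambridge University Press.
\bibitem{LG} Le Gall, J.-F. (1986). Propri\'et\'es d'intersection des marches al\'eatoires I. \emph{Comm. Math. Phys.} {\bf 104}, 471--507.
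\bibitem{Lik} Likhtarov, A. \emph{Shortest Paths in Line Arrangements}. Thesis, University of British Columbia.
\bibitem{SW} Schneider, R. and Weil, W. (2008). \emph{Stochastic and Integral Geometry}. Springer, Berlin.
\bibitem{VGS} Voss, F., Gloaguen, C. and Schmidt, V. (2009). Scaling limits for shortest path lengths along the edges of stationary tessellations. Supplementary material. arXiv:0912.4516.
\end{thebibliography}

\end{document}
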